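\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\LL}{\mathcal L}
\newcommand{\FC}{\mathcal{F}C_b^\infty}
\newcommand{\SSS}{\mathcal S}
\newcommand{\vep}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\def\<{\langle}
\def\>{\rangle}

\title{\bf $L^p$-Uniqueness of the stochastic quantization operator of $P(\Phi)_2$ fields in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stochastic quantization operator of the $P(\Phi)_2$ field on $\rr^2$ is essentially self-adjoint on smooth cylinder functions, and $L^p$-unique for all $1\le p<\infty$. This holds for every Gibbs measure, at every coupling, and for white as well as regularized noise. The proof rests on a uniqueness theorem for signed solutions of the associated Fokker-Planck equation. Markov uniqueness and the equality of the weak and strong Sobolev spaces follow.
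\end{abstract}

\section{Introduction}

Let $P$ be a real polynomial of even degree $n\ge4$ with positive leading coefficient. On $\rr^2$ put $A=1-\Delta$ and $Q=A^{-\sigma}$, where $0\le\sigma\le1$. Let $\FC$ be the space of functions
$$
F(\phi)=f(\<\phi,h_1\>,\dots,\<\phi,h_k\>),\qquad f\in C_b^\infty(\rr^k),\ h_i\in C_0^\infty(\rr^2),
$$
of a distribution $\phi$, and let $\nabla F=\sum_i\partial_if\,h_i$. We consider on $\FC$ the operator
\begin{equation}\label{L}
\LL F=\sum_{i,j}\partial_i\partial_jf\,\<h_i,Qh_j\>+\<-A\phi+b(\phi),Q\nabla F\>,\qquad b(\phi)=-\wick{P'(\phi)},
\end{equation}
where the colons denote Wick ordering. It is the pre-generator of
$$
d\phi_t=Q(-A\phi_t+b(\phi_t))\,dt+\sqrt2\,Q^{1/2}dW_t,
$$
with $W$ a cylindrical Wiener process on $L^2(\rr^2)$. For $\sigma=0$ this is the stochastic quantization equation of Parisi and Wu \cite{PW}. The corresponding Fokker-Planck equation for measures $\nu_t$ is
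\begin{equation}\label{FP}
\nu_t(F)-\nu_0(F)=\int_0^t\nu_s(\LL F)\,ds,\qquad\forall F\in\FC .
\end{equation}

The operator $\LL$ is symmetric with respect to each $P(\Phi)_2$ Gibbs measure $\mu$. It is an old problem to decide whether it is essentially self-adjoint in $L^2(\mu)$ (strong uniqueness), or at least has only one Markovian self-adjoint extension (Markov uniqueness). Let us recall what is known.

\begin{description}
\item{a)} Weak solutions with $\sigma>0$ were constructed by Jona-Lasinio and Mitter \cite{JM} in finite volume and by Borkar, Chari and Mitter \cite{BCM} in infinite volume. Albeverio and R\"ockner \cite{AR} covered $\sigma=0$ by means of Dirichlet forms.

\item{b)} In finite volume and with regularized noise, Markov uniqueness is due to R\"ockner and Zhang \cite{RZ}, and strong uniqueness to Liskevich and R\"ockner \cite{LR} and Da Prato and Tubaro \cite{DT}. Exponential and trigonometric interactions on the torus are treated in \cite{AKMR}.

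\item{c)} In infinite volume, strong uniqueness was proved for lattice systems \cite{AKR95} and for $P(\phi)_1$ fields \cite{KR}. These proofs use a lower bound on the second derivative of the interaction. The distribution $\wick{P''(\phi)}$ has no such bound.

\item{d)} For $\sigma=0$ the equation was solved pathwise by Da Prato and Debussche \cite{DD} on the torus and by Mourrat and Weber \cite{MW} on the plane. From this R\"ockner, Zhu and Zhu \cite{RZZ} derived \emph{restricted} Markov uniqueness, that is, uniqueness among the extensions given by quasi-regular Dirichlet forms. To our knowledge this is the best result for $P(\Phi)_2$ on $\rr^2$. It leaves both questions open.
\end{description}

We answer both questions affirmatively (Theorem \ref{main}). The Gibbs measure need not be unique, pure or translation invariant, and no growth condition is imposed on it.

On Riemannian manifolds, Qian and Wu \cite{QW} reduce the core property of a pre-generator to uniqueness for integrable, signed solutions of the Fokker-Planck equation. They read this uniqueness as the statement that the boundary is \emph{no entrance}. They then verify it by passing to a one-dimensional integral inequality with positive kernel and summing its iterates. We follow them in the reduction to the Fokker-Planck equation. A similar one-dimensional inequality appears in our estimates for the dual equation. Here the boundary has two parts.

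{\bf 1) Spatial infinity.} Switch the interaction off wherever the local size of the field exceeds $K$. The one-dimensional inequality shows that, up to time one, a perturbation at $x$ changes a local observable by at most $e^{CK^4-|x|/4}$. So only $O(K^8)$ unit cells matter.

{\bf 2) Large fields.} In those cells the field exceeds $K$ only on a set of small mass, but this mass need not be small enough to compensate $e^{CK^4}$. The noise, however, smooths the semigroup within the time $K^{-4}$, before the exponential growth begins. This replaces $e^{CK^4}$ by $K^5$, and a polynomial moment is then sufficient.

Section 2 contains the preliminaries. In Section 3 we prove uniqueness for \eqref{FP} under a moment condition. In Section 4 we show that every Gibbs measure satisfies this condition, and deduce the $L^p$-uniqueness of $\LL$.

\section{Wick powers and $L^p$-uniqueness of the pre-generator}

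We write $\|\cdot\|_s$ for the norm of $H^s(\rr^2)$, $\mathcal C^s$ for the Besov space $B^s_{\infty,\infty}(\rr^2)$, $\SSS$ for the Schwartz space, and $\<x\>=(1+|x|^2)^{1/2}$. The derivative in the direction $v$ is $\partial_v$. Recall that $H^{5/4}$ is an algebra of bounded functions and that (see \cite[Chap.~2]{BCD})
\begin{equation}\label{prod}
\|v\xi\|_{-1/8}\le C\|v\|_{5/4}\|\xi\|_{-1/8}.
\end{equation}

\subsection{Wick powers and the state space}

Let $\mu_0$ be the centered Gaussian measure with covariance $A^{-1}$. Fix a radial mollifier $0\le\rho\in C_0^\infty(B(0,1))$ and put $\phi_\vep=\rho_\vep*\phi$, where $\vep$ always runs through $2^{-j}$, $j\ge0$. Let $\wick{\phi_\vep^k}$ be the $k$-th monic Hermite polynomial of variance $\int\phi_\vep(0)^2d\mu_0$, evaluated at $\phi_\vep$. Wick ordering is extended to polynomials by linearity. We have
\begin{equation}\label{binom}
\wick{(\phi+v)_\vep^k}=\sum_{i=0}^k\binom ki\wick{\phi_\vep^{k-i}}\,v_\vep^i .
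\end{equation}

Choose $\chi\in C_0^\infty(B(0,1))$ whose translates $\chi_x$, $x\in\zz^2$, have sum $1$. Choose $\zeta\in C_0^\infty(B(0,3))$ equal to $1$ on $B(0,2)$, with translates $\zeta_x$. The local size of the field is measured by
$$
N_x^\vep(\phi)=\Big(1+\sum_{k=1}^{n-1}\|\chi_x\wick{\phi_\vep^k}\|_{-1/8}^2\Big)^{1/2}.
$$
If $\chi_x\wick{\phi^k_\vep}$ converges in $H^{-1/8}$ for every $k<n$, put $N_x=\lim N_x^\vep$. Otherwise put $N_x=+\infty$. Where all $N_x$ are finite, the limits define the distributions $\wick{\phi^k}$, $k<n$, and hence $b(\phi)$.

We use two classical facts about the free field.
\begin{description}
\item{\bf (G1)} (\cite{DD,MW}) For $\theta\in C_0^\infty(\rr^2)$, $k\ge1$ and $\kappa>0$, $\theta\wick{\phi_\vep^k}$ converges in $\mathcal C^{-\kappa}$, both $\mu_0$-a.s.\ and in $L^p(\mu_0)$ for all $p<\infty$. In particular $N_x\in L^p(\mu_0)$.

\item{\bf (G2)} (\cite{Si,GJ}) Let $D$ be a disc. Then $U_D=\lim\int_D\wick{P(\phi_\vep)}\,dy$ and $e^{-U_D}$ belong to $L^p(\mu_0)$ for all $p<\infty$. For $F,G\in\FC$ and $h\in C_0^\infty(\rr^2)$, the measure $\tilde\mu=e^{G-U_D}\mu_0$ satisfies
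$$
\int\partial_hF\,d\tilde\mu=-\int F\beta_h\,d\tilde\mu,\qquad
\beta_h=-\<\phi,Ah\>-\int_D\wick{P'(\phi)}\,h\,dy+\partial_hG .
$$
\end{description}

Put $\Lambda=QA=A^{1-\sigma}$ and $M_t=e^{-t\Lambda}Q$.

\begin{lem}\label{kernel}
If $\xi\in H^{-1/8}$ is supported in $\overline B(x,1)$, then
$$
\|\zeta_yM_t\xi\|_{5/4}\le Ct^{-3/4}e^{-|x-y|/2}\|\xi\|_{-1/8},\qquad 0<t\le1,\ x,y\in\zz^2 .
$$
\end{lem}

\begin{proof}
We may take $x=0$. Choose $a\in\rr^2$ with $|a|=1/2$ and $a\cdot y=|y|/2$, and let $e_a$ be the function $w\mapsto e^{a\cdot w}$. The operator $e_aM_te_{-a}$ is the Fourier multiplier $z^{-\sigma}\exp(-tz^{1-\sigma})$, where $z=\frac34+|k|^2+2ia\cdot k$. Here $|\arg z|\le\pi/4$, and $|z|$ is comparable with $\<k\>^2$. Since $\frac{11}{16}-\sigma\le\frac34(1-\sigma)$,
$$
\<k\>^{11/8}\,|z^{-\sigma}\exp(-tz^{1-\sigma})|\le C|z|^{\frac34(1-\sigma)}\exp(-t|z|^{1-\sigma}/\sqrt2)\le Ct^{-3/4}.
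$$
Therefore
$$
\|\zeta_yM_t\xi\|_{5/4}\le Ce^{-|y|/2}\|e_aM_t\xi\|_{5/4}\le Ct^{-3/4}e^{-|y|/2}\|e_a\xi\|_{-1/8}.
$$
Finally $\|e_a\xi\|_{-1/8}\le C\|\xi\|_{-1/8}$ by the condition on the support.
\end{proof}

Our state space is the separable Hilbert space
$$
E=\{\phi\in\SSS':\ \|\phi\|_E:=\|\<\cdot\>^{-3}A^{-1}\phi\|_{L^2}<\infty\}.
$$
The embedding $L^2(\rr^2)\subset E$ is Hilbert-Schmidt, and $C_0^\infty(\rr^2)$ is dense in $E^*$. The symbols of $Q$ and $e^{-t\Lambda}$ are bounded together with their derivatives, so $Q$ is bounded on $E$ and $(e^{-t\Lambda})$ is a $C_0$-semigroup on $E$. For $\xi$ as in Lemma \ref{kernel}, the case $\sigma=t=1$ of that lemma gives $\|\xi\|_E\le C\<x\>^{-3}\|\xi\|_{-1/8}$. Hence
\begin{equation}\label{Enorm}
\|\phi\|_E+\|b(\phi)\|_E\le C\sum_{x\in\zz^2}\<x\>^{-3}N_x(\phi).
\end{equation}
In particular \eqref{L} makes sense wherever this sum is finite.

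\subsection{Background on $L^p$-uniqueness}

Let $\mu$ be a probability measure on $E$ such that $\LL$ maps $\FC$ into $L^p(\mu)$ for all $p<\infty$, and
\begin{equation}\label{sym}
\int F\,\LL G\,d\mu=-\int\<\nabla F,Q\nabla G\>\,d\mu,\qquad F,G\in\FC .
\end{equation}
The Friedrichs extension of $\LL$ generates a symmetric Markov semigroup $(T_t)$. It consists of contractions of every $L^p(\mu)$. For $p<\infty$ it is strongly continuous and its generator extends $\LL$.

\begin{defn}
Let $1\le p<\infty$. The operator $\LL$ is $L^p(\mu)$-unique if $\FC$ is a core for the generator of $(T_t)$ in $L^p(\mu)$.
\end{defn}

\begin{thm}\label{equiv}
{\rm(see \cite[Chap.~1]{Eb})} Let $p'$ be the exponent conjugate to $p\in[1,\infty)$. Then $L^p(\mu)$-uniqueness is equivalent to each of the following.
\begin{description}
\item{(i)} If $u\in L^{p'}(\mu)$ and $\int u\,(1-\LL)F\,d\mu=0$ for all $F\in\FC$, then $u=0$.
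\item{(ii)} No $C_0$-semigroup on $L^p(\mu)$ other than $(T_t)$ has a generator extending $\LL$.
\end{description}
For $p=2$ it is also equivalent to essential self-adjointness.
\end{thm}

\section{Uniqueness of the Fokker-Planck equation}

No reference measure is used in this section.

\subsection{Main result}

\begin{defn}
An admissible solution on $[0,T]$ is a measurable family $(\nu_t)$ of finite signed Borel measures on $E$ such that
\begin{equation}\label{mom}
\sup_{t\le T}\ \sup_{x\in\zz^2}\int N_x^{15}\,d|\nu_t|<\infty
\end{equation}
and \eqref{FP} holds for all $t\le T$.
\end{defn}

\begin{thm}\label{thmFP}
Two admissible solutions with the same initial value coincide.
\end{thm}

\subsection{Proof of Theorem \ref{thmFP}}

By linearity and iteration in time we may assume that $\nu_0=0$ and $T\le1$. We must show that $\nu_t=0$. By \eqref{Enorm} and \eqref{mom},
\begin{equation}\label{first}
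\sup_{t\le T}\int(1+\|\phi\|_E+\|b(\phi)\|_E)\,d|\nu_t|<\infty .
\end{equation}
Let $C_b^k(E)$ be the space of functions with bounded continuous Fr\'echet derivatives of orders $0,\dots,k$. Introduce the Ornstein-Uhlenbeck semigroup
$$
R_tF(\phi)=\ee F(e^{-t\Lambda}\phi+Y_t),\qquad Y_t=\sqrt2\int_0^te^{-(t-s)\Lambda}Q^{1/2}dW_s .
$$

\begin{lem}\label{mild}
For every $F\in C_b^1(E)$ and $t\le T$,
\begin{equation}\label{mildeq}
\nu_t(F)=\int_0^t\nu_s(\partial_{Qb}R_{t-s}F)\,ds .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{first} and dominated convergence, \eqref{FP} extends to $F=e^{i\<\phi,h\>}$ with $h\in\SSS$. For such $F$ put $F_s=R_{t-s}F$. Then $F_s=c_se^{i\<\phi,h_s\>}$, where $c_s$ and $h_s=e^{-(t-s)\Lambda}h\in\SSS$ are smooth in $s$, and
$$
\partial_sF_s+\LL F_s=\partial_{Qb}F_s .
$$
For $s<s'$ we have
$$
\nu_{s'}(F_{s'})-\nu_s(F_s)=\int_s^{s'}\nu_r(\LL F_{s'})\,dr+\nu_s(F_{s'}-F_s),
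$$
and $|\nu_r(\LL F_{s'}-\LL F_r)|\le C|s'-r|$ by \eqref{first}. So $s\mapsto\nu_s(F_s)$ is Lipschitz, with derivative $\nu_s(\partial_{Qb}F_s)$ for a.e.\ $s$. This proves \eqref{mildeq} for trigonometric polynomials.

By \eqref{first}, the identity \eqref{mildeq} is stable under pointwise convergence of $F$ and of its directional derivatives, as long as $F$ stays bounded in $C_b^1(E)$. It therefore holds for $C_b^1$ functions of finitely many coordinates $\<\phi,h_i\>$. For general $F$, take an orthonormal basis of $E$ whose coordinate functionals lie in $\SSS$, with projections $\Pi_k$, and approximate $F$ by $F\circ\Pi_k$.
\end{proof}

We next truncate the drift, cell by cell. Let $\vartheta:\rr\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Given $K,r\ge1$ and $\vep$, put
$$
\tilde b_x(\phi)=-\vartheta\big(N_x^\vep(\phi)^2/K^2\big)\,\chi_x\wick{P'(\phi_\vep)}\quad\text{if }|x|\le r,
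$$
put $\tilde b_x=0$ if $|x|>r$, and let $\tilde b=\sum_x\tilde b_x$. In the rest of this section, constants denoted by $C$, $C_0$ and $C_F$ do not depend on $K,r,\vep$ or $x$.

\begin{lem}\label{lip}
The map $\tilde b_x:E\to H^{-1/8}$ is smooth with bounded derivatives of every order, and its values are supported in $\overline B(x,1)$. Moreover
$$
\|\tilde b_x\|_{-1/8}\le CK,\qquad \|\partial_v\tilde b_x\|_{-1/8}\le CK\|\zeta_xv\|_{5/4}.
$$
\end{lem}

\begin{proof}
By \eqref{binom}, $\partial_v\wick{\phi_\vep^k}=k\wick{\phi_\vep^{k-1}}\,v_\vep$. On the support of $\chi_x$ we have $v_\vep=\rho_\vep*(\zeta_xv)$. Thus \eqref{prod} gives, for $k<n$,
$$
\|\chi_x\partial_v\wick{\phi_\vep^k}\|_{-1/8}\le CN_x^\vep\|\zeta_xv\|_{5/4},\qquad
|\partial_v(N_x^\vep)^2|\le C(N_x^\vep)^2\|\zeta_xv\|_{5/4}.
$$
Both inequalities of the lemma follow, because $N_x^\vep\le2K$ on the support of the cut-off. The derivatives of $\chi_x\wick{\phi_\vep^k}$ of any order are products of a lower Wick power $\chi_x\wick{\phi_\vep^l}$ with mollified directions. Since $v\mapsto\zeta_xv_\vep$ is bounded from $E$ to $H^{5/4}$, all derivatives of $\tilde b_x$ are bounded on $E$, by constants which may depend on $K,\vep,x$.
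\end{proof}

In particular $Q\tilde b:E\to E$ is smooth and bounded, with bounded derivatives. Let $X_t$ be the solution of
$$
X_t=e^{-t\Lambda}\phi+\int_0^tM_{t-s}\tilde b(X_s)\,ds+Y_t,
$$
and put $S_tF(\phi)=\ee F(X_t)$. We recall the standard facts for such coefficients (\cite[Chap.~9]{DZ1}, \cite[Section 7.1]{DZ2}). The solution is differentiable in $\phi$, and its derivative solves the linearized equation. The semigroup $(S_t)$ acts on $C_b^2(E)$, boundedly for $t\le1$. For $F\in C_b^2(E)$,
\begin{align}
S_tF&=R_tF+\int_0^tR_{t-s}(\partial_{Q\tilde b}S_sF)\,ds,\label{duh}\\
F(X_t)&=S_tF(\phi)+\sqrt2\int_0^tDS_{t-s}F(X_s)[Q^{1/2}dW_s].\label{mart}
\end{align}

\begin{lem}\label{dual}
For $F\in\FC$ and $t\le T$,
$$
\nu_t(F)=\int_0^t\nu_s\big(\partial_{Q(b-\tilde b)}S_{t-s}F\big)\,ds .
$$
\end{lem}

\begin{proof}
The functions $H_\tau=\partial_{Q\tilde b}S_\tau F$, $\tau\le1$, are bounded in $C_b^1(E)$. By \eqref{duh}, Fubini's theorem and Lemma \ref{mild},
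\begin{align*}
\int_0^t\nu_s(\partial_{Qb}S_{t-s}F)\,ds
&=\nu_t(F)+\int_0^td\tau\int_0^{t-\tau}\nu_s(\partial_{Qb}R_{t-\tau-s}H_\tau)\,ds\\
&=\nu_t(F)+\int_0^t\nu_{t-\tau}(H_\tau)\,d\tau .\qedhere
\end{align*}
\end{proof}

The next proposition is the heart of the proof. It gives one estimate for each part of the boundary.

\begin{prop}\label{key}
Let $F\in\FC$, and let $\xi\in H^{-1/8}$ be supported in $\overline B(x,1)$. For $0<t\le1$ we have, everywhere on $E$,
\begin{align}
|\partial_{Q\xi}S_tF|&\le C_F\,t^{-3/4}\,e^{C_0K^4t-|x|/4}\,\|\xi\|_{-1/8},\label{far}\\
|\partial_{Q\xi}S_tF|&\le C_F\,t^{-3/4}\,K^5\,\|\xi\|_{-1/8}.\label{near}
\end{align}
\end{prop}

\begin{proof}
Let $\|\xi\|_{-1/8}=1$. The derivative $J_t=\partial_{Q\xi}X_t$ satisfies
$$
J_t=M_t\xi+\sum_{|z|\le r}\int_0^tM_{t-s}\,(\partial_{J_s}\tilde b_z)(X_s)\,ds .
$$
Put
$$
j(t)=\sup_{y\in\zz^2}e^{|y-x|/4}\|\zeta_yJ_t\|_{5/4}.
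$$
As $J_s$ is bounded in $E$, Lemmas \ref{kernel} and \ref{lip} show that $t^{3/4}j(t)$ is bounded on $(0,1]$. We also have
$$
e^{|y-x|/4}e^{-|y-z|/2}e^{-|z-x|/4}\le e^{-|y-z|/4},
$$
which is summable in $z$. So the same two lemmas yield the one-dimensional inequality
$$
j(t)\le Ct^{-3/4}+CK\int_0^t(t-s)^{-3/4}j(s)\,ds .
$$
The iterates of its kernel are $I_0(t)=t^{-3/4}$ and
$$
I_k(t)=\int_0^t(t-s)^{-3/4}I_{k-1}(s)\,ds=\frac{\Gamma(1/4)^{k+1}}{\Gamma((k+1)/4)}\,t^{(k-3)/4}.
$$
Since $\sum_{k\ge0}w^k/\Gamma((k+1)/4)\le Ce^{2w^4}$ for $w\ge0$, we obtain the deterministic bound
\begin{equation}\label{series}
j(t)\le C\sum_{k\ge0}(CK)^kI_k(t)\le Ct^{-3/4}e^{C_0K^4t}.
\end{equation}
The test functions of $F$ have compact support. Hence
$$
|\partial_{Q\xi}S_tF|=|\ee\<J_t,\nabla F(X_t)\>|\le C_Fe^{-|x|/4}\,\ee j(t),
$$
and \eqref{far} follows.

Now let $\tau=K^{-4}$. For $t\le\tau$, \eqref{near} is a consequence of \eqref{far}. For $t>\tau$ write $S_tF=S_\tau H$, where $H=S_{t-\tau}F$ satisfies $|H|\le\sup|F|$. We use the argument of Bismut, Elworthy and Li \cite{EL}. For $\tau/2\le s\le\tau$, \eqref{series} gives
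$$
\|Q^{-1/2}J_s\|_0\le\|J_s\|_{5/4}\le\sum_y\|\chi_y\zeta_yJ_s\|_{5/4}\le Cj(s)\le C\tau^{-3/4}.
$$
So $\mathcal I=\int_{\tau/2}^\tau\<Q^{-1/2}J_s,dW_s\>$ satisfies $\ee\,\mathcal I^2\le C\tau^{-1/2}$. By \eqref{mart}, It\^o's isometry and the chain rule,
$$
\ee[H(X_\tau)\,\mathcal I]=\sqrt2\int_{\tau/2}^\tau\ee\,DS_{\tau-s}H(X_s)[J_s]\,ds=\frac\tau{\sqrt2}\,\partial_{Q\xi}S_\tau H(\phi).
$$
Thus $|\partial_{Q\xi}S_tF|\le C\tau^{-5/4}\sup|F|=CK^5\sup|F|$, which proves \eqref{near}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFP}]
In Lemma \ref{dual} write $b-\tilde b=\sum_x(\chi_xb-\tilde b_x)$. This series converges in $E$, $|\nu_s|$-a.e. Apply \eqref{near} to the terms with $|x|\le r$ and \eqref{far} to the others. Using \eqref{mom} for the latter, we get
$$
|\nu_t(F)|\le C_FK^5\sum_{|x|\le r}\int_0^t\frac{ds}{(t-s)^{3/4}}\int\|\chi_xb-\tilde b_x\|_{-1/8}\,d|\nu_s|+C_Fe^{C_0K^4-r/8}.
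$$
Let $\vep\to0$. Where $N_x<\infty$, $\tilde b_x$ converges in $H^{-1/8}$ to $\vartheta(N_x^2/K^2)\chi_xb$, and its norm stays below $CK$. The limit of the integrand is at most
$$
CN_x1_{\{N_x>K\}}\le CK^{-14}N_x^{15}.
$$
By dominated convergence and \eqref{mom},
$$
|\nu_t(F)|\le C_F\big(K^{-9}r^2+e^{C_0K^4-r/8}\big).
$$
Take $r=8(C_0+1)K^4$ and let $K\to\infty$. Then $\nu_t(F)=0$ for all $F\in\FC$, so $\nu_t=0$.
\end{proof}

\section{Gibbs measure case: $L^p$-uniqueness of $\LL$}

For an open set $O\subset\rr^2$ let $\Sigma(O)$ be the $\sigma$-field generated by $\<\phi,h\>$, $h\in C_0^\infty(O)$. Let $\mu$ be a probability measure on the space of distributions on $\rr^2$. We assume only that it is a $P(\Phi)_2$ Gibbs measure, that is, that it satisfies the DLR equations of Guerra, Rosen and Simon \cite{GRS}. We need them in the following form.

\medskip\noindent
{\bf Assumption (A).} For every disc $D=B(0,R)$ there is a function $\psi\ge0$ such that
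$$
\mu=\psi\,e^{-U_D}\mu_0\quad\text{on }\Sigma(D),
$$
and $\psi$ is $\Sigma(O)$-measurable, up to $\mu_0$-null sets, for every open $O\supset\partial D$.

\begin{thm}\label{main}
Let $\mu$ satisfy {\bf (A)} and let $0\le\sigma\le1$. Then $\mu(E)=1$, $\LL$ maps $\FC$ into $L^p(\mu)$ for all $p<\infty$, and \eqref{sym} holds. The operator $(\LL,\FC)$ is $L^p(\mu)$-unique for every $1\le p<\infty$. In particular it is essentially self-adjoint in $L^2(\mu)$.
\end{thm}

We first need a moment bound which does not depend on the boundary condition. Bounds of this kind are known from the pathwise theory; see Moinat and Weber \cite{MoW} for the quartic interaction. We give a proof for general $P$, using the decomposition of \cite{DD} and a local form of the energy estimates of \cite{MW,TW}.

\begin{lem}\label{apriori}
Let $\tilde\mu=e^{G-U_D}\mu_0$ be a probability measure, with $D$ a disc and $G\in\FC$. Suppose that $B(x,5)\subset D$ and that the test functions of $G$ vanish on $B(x,5)$. Then for every integer $p\ge1$,
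$$
\int N_x^p\,d\tilde\mu\le C_p,
$$
where $C_p$ does not depend on $x$, $D$ or $G$.
\end{lem}

\begin{proof}
By translation we may take $x=0$. Write $B_r=B(0,r)$, and fix $\theta\in C_0^\infty(B_5)$ equal to $1$ on $B_4$.

{\bf Step 1: a stationary process.} By (G2), $\tilde\mu$ has a logarithmic derivative $\beta_h\in L^2(\tilde\mu)$ along every $h\in C_0^\infty(\rr^2)$. Also $\|\phi\|_E\in L^2(\tilde\mu)$, and $L^2(\rr^2)\subset E$ is Hilbert-Schmidt. Under these conditions the theorem of Albeverio and R\"ockner \cite{AR} provides a continuous $E$-valued process $(\phi_t)_{t\ge-4}$, with law $\tilde\mu$ at each time, and a cylindrical Wiener process $W$, such that
$$
d\<\phi_t,h\>=\beta_h(\phi_t)\,dt+\sqrt2\,\<h,dW_t\>,\qquad h\in C_0^\infty(\rr^2).
$$
Let $dZ=-AZ\,dt+\sqrt2\,dW$, where $Z_{-4}$ has law $\mu_0$ and is independent of $W$. Then each $Z_t$ has law $\mu_0$. For $0<\kappa<1/8$ put
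$$
\Xi_t=1+\sum_{k=1}^{n-1}\|\theta\wick{Z_t^k}\|_{\mathcal C^{-\kappa}} .
$$
By (G1) its moments are finite, and they do not depend on $t,D,G$.

The difference $v=\phi-Z$ solves $(\partial_t+A)v=b(\phi)$ in $(-4,4)\times B_5$. The density of $\tilde\mu$ is in $L^2(\mu_0)$, so almost surely every power of $\|\theta b(\phi_t)\|_{-1/8}$ is integrable over $(-4,4)$. Hence $\int_{-4}^te^{-(t-s)A}\theta b(\phi_s)\,ds$ is continuous in $H^{5/4}$. Its difference with $v$ solves the homogeneous equation in $(-4,4)\times B_4$, and is smooth there. Thus $v$ is continuous in time with values in $H^{5/4}_{loc}(B_4)$. By \eqref{prod} we may let $\vep\to0$ in \eqref{binom}, for a.e.\ $t$. This gives
\begin{equation}\label{veq}
(\partial_t+A)v+av^{n-1}=-\sum_{k=0}^{n-2}\xi_kv^k\quad\text{in }(-4,4)\times B_4,
\end{equation}
where $a>0$ is the leading coefficient of $P'$ and $\xi_k=\wick{P^{(k+1)}(Z)}/k!$.

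{\bf Step 2: an inequality in the radius.} Fix an integer $i\ge1$. Put $q=2i+n-2$, which is even, and $\kappa=1/(2q^2)$. For $2\le r\le3$ let
$$
m_r(t)=\int_{B_r}\big(1+|\nabla(v^i)|^2+v^q\big)\,dy,\qquad \mathcal M(r)=\int_{-r}^rm_r(t)\,dt .
$$
By Step 1, $\mathcal M(3)<\infty$ a.s. Let $2\le r<r'\le3$. Choose $\eta\in C_0^\infty((-r',r')\times B_{r'})$ with values in $[0,1]$, equal to $1$ on $(-r,r)\times B_r$, and with derivatives of order $k\le2$ bounded by $C(r'-r)^{-k}$. Locally $v$ is bounded, $v\in L^2_tH^1$ and $\partial_tv\in L^2_tH^{-1}$. So we may test \eqref{veq} with $\eta v^{2i-1}$:
\begin{multline}\label{energy}
\iint\eta\Big(\frac{2i-1}{i^2}|\nabla(v^i)|^2+v^{2i}+av^q\Big)\\
=\frac1{2i}\iint v^{2i}(\partial_t+\Delta)\eta-\sum_{k=0}^{n-2}\int\<\xi_k,\eta v^{2i-1+k}\>\,dt .
\end{multline}
Every power $v^l$ on the right has $i\le l\le q-1$. Write $m=m_{r'}(t)\ge1$ and take norms over $B_{r'}$. H\"older's inequality, and the embedding of $H^1$ in every $L^s$ with $s<\infty$, give
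$$
\|v^l\|_{L^1}\le Cm^{1-1/q},\qquad
\|\nabla(v^l)\|_{L^1}\le C\|\nabla(v^i)\|_{L^2}\|v^{l-i}\|_{L^2}\le Cm^{q}.
$$
By duality between $\mathcal C^{-\kappa}$ and $B^\kappa_{1,1}$, and interpolation,
$$
|\<\xi,w\>|\le C\|\xi\|_{\mathcal C^{-\kappa}}\|w\|_{L^1}^{1-\kappa}\|w\|_{W^{1,1}}^{\kappa}.
$$
Since $(1-1/q)(1-\kappa)+q\kappa\le1-1/(2q)$, \eqref{energy} and Young's inequality yield
\begin{align*}
\mathcal M(r)&\le C(r'-r)^{-2}\int_{-r'}^{r'}\Xi_t\,m_{r'}(t)^{1-1/(2q)}dt\\
&\le\frac12\mathcal M(r')+C(r'-r)^{-4q}\int_{-3}^3\Xi_t^{2q}\,dt .
\end{align*}
Iterate this along $r_k=3-\lambda^k$, $k\ge0$, where $\lambda^{4q}=3/4$. We obtain $\mathcal M(2)\le C\int_{-3}^3\Xi_t^{2q}dt$. Hence
\begin{equation}\label{H1}
\ee\int_{-2}^2\|v_t^i\|_{H^1(B_2)}^2\,dt\le C_i\qquad\text{for every }i\ge1,
\end{equation}
with $C_i$ independent of $D$ and $G$.

{\bf Step 3: the Wick powers.} Now take $\kappa=1/(16p)$. Multiplication is bounded from $\mathcal C^{-\kappa}\times H^{2\kappa}$ to $H^{-1/8}$ (\cite[Chap.~2]{BCD}). By the limit form of \eqref{binom} and interpolation, with norms over $B_2$,
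$$
N_0(\phi_t)\le C\,\Xi_t\sum_{i=0}^{n-1}\|v_t^i\|_{L^2}^{1-2\kappa}\|v_t^i\|_{H^1}^{2\kappa}.
$$
As $2\kappa p\le1$, Young's inequality gives
$$
N_0(\phi_t)^p\le C\,\Xi_t^{4p}+C\sum_{i=1}^{n-1}\big(\|v_t^i\|_{L^2}^{4p}+\|v_t^i\|_{H^1}^2\big).
$$
Moreover $\|v^i\|_{L^2}^{4p}\le C\|v^{2pi}\|_{L^2}^2$. Integrate over $(-2,2)$, take expectations and use \eqref{H1}. Since $\phi_t$ has law $\tilde\mu$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf (1) Moments.} Let $D=B(0,R)$ with $R>6$, and let $\psi$ be as in {\bf (A)}. Put $O=\{|y|>R-1\}$. Since $\psi\ge0$ is $\Sigma(O)$-measurable, it is the limit in $L^1(e^{-U_D}\mu_0)$ of functions $e^{G_k}$, where $G_k\in\FC$ has test functions in $C_0^\infty(O)$. After adding constants to $G_k$, the measures $\tilde\mu_k=e^{G_k-U_D}\mu_0$ are probability measures. They converge to $\mu$ in total variation on $\Sigma(D)$. For $|x|\le R-6$ the function $N_x$ is $\Sigma(D)$-measurable and Lemma \ref{apriori} applies to each $\tilde\mu_k$. As $R$ is arbitrary, Fatou's lemma gives
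\begin{equation}\label{allmom}
\sup_{x\in\zz^2}\int N_x^p\,d\mu<\infty\qquad\text{for all }p<\infty .
\end{equation}
By \eqref{Enorm}, $\mu(E)=1$ and $\LL F\in L^p(\mu)$ for all $F\in\FC$ and $p<\infty$.

{\bf (2) Symmetry.} Let $F\in\FC$ and $h\in C_0^\infty(\rr^2)$, and take $R$ large. By (G2), the identity
\begin{equation}\label{ibp}
\int\partial_hF\,d\mu=-\int F\,\<-A\phi+b(\phi),h\>\,d\mu
\end{equation}
holds with $\tilde\mu_k$ in place of $\mu$. The integrands are $\Sigma(D)$-measurable. By Lemma \ref{apriori} they are bounded in $L^2(\tilde\mu_k)$, uniformly in $k$. So \eqref{ibp} holds for $\mu$. By \eqref{Enorm} and \eqref{allmom} it extends to $h\in\SSS$. If $G=g(\<\phi,h_1\>,\dots,\<\phi,h_l\>)$, apply it to the function $F\partial_ig$ and the direction $Qh_i$, and sum over $i$. This gives \eqref{sym}.

{\bf (3) Uniqueness.} Let $u\in L^{p'}(\mu)$ be as in Theorem \ref{equiv}(i). Then $e^tu\,\mu$ solves \eqref{FP}. So does $(T_tu)\mu$, because $T_t$ is symmetric and $T_tF-F=\int_0^tT_s\LL F\,ds$ in $L^p(\mu)$. Since $p'>1$, both solutions are admissible by H\"older's inequality and \eqref{allmom}. Theorem \ref{thmFP} gives $T_tu=e^tu$. But $T_t$ is a contraction of $L^1(\mu)$, so $u=0$.
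\end{proof}

\begin{cor}
Let $\mu$ satisfy {\bf (A)}.
\begin{description}
\item{(a)} Markov uniqueness holds: exactly one symmetric Dirichlet form on $L^2(\mu)$ has a generator extending $\LL$.

\item{(b)} If $u\in L^q(\mu)$ for some $q>1$ and $\int u\,\LL F\,d\mu=0$ for all $F\in\FC$, then $T_tu=u$ for all $t\ge0$.

\item{(c)} Let $\mathcal W$ be the space of $u\in L^2(\mu)$ which have a weak gradient $\nabla u\in L^2(\mu;L^2(\rr^2))$, in the sense that
$$
\int\<\nabla u,h\>F\,d\mu=-\int u\,\big(\partial_hF+F\<-A\phi+b(\phi),h\>\big)\,d\mu
$$
for all $F\in\FC$ and $h\in C_0^\infty(\rr^2)$. Then $\FC$ is dense in $\mathcal W$ for the norm $\big(\int(u^2+\|\nabla u\|_0^2)\,d\mu\big)^{1/2}$.
\end{description}
\end{cor}

\begin{proof}
(a) The operator $\LL$ has only one self-adjoint extension.

(b) Both $u\mu$ and $(T_tu)\mu$ are admissible solutions of \eqref{FP}.

(c) The space $\mathcal W$ is a Hilbert space, and it contains $\FC$ by \eqref{ibp}. If $u\in\mathcal W$ is orthogonal to $\FC$, then $\int u\,(1-\LL)F\,d\mu=0$ for all $F\in\FC$, with $\sigma=0$. Hence $u=0$.
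\end{proof}

\begin{example}
Let $P(s)=\lambda s^4$ with $\lambda$ large. There are then at least two phases (Glimm, Jaffe and Spencer \cite{GJS}). Theorem \ref{main} applies to each of them and to their mixtures. So strong uniqueness of the dynamics persists where uniqueness of the Gibbs measure fails. For the construction of infinite volume states with a general $P$, see Fr\"ohlich and Simon \cite{FS}.
\end{example}

\begin{remarks}
The exponent $15$ in \eqref{mom} has not been optimized. Theorem \ref{main} does not include $p=\infty$, because a density which is only in $L^1(\mu)$ need not satisfy \eqref{mom}.
\end{remarks}

\end{document}
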